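# Splash singularities from small critical data for the Navier–Stokes equations with a free surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maximal $L^1$-regularity yields global solutions of the three-dimensional free boundary problem for the Navier–Stokes equations when the initial surface is flat and the velocity is small in $\dot B^{-1+3/p}_{p,1}$. We prove that the summability index $1$ cannot be raised. For every $r>1$ there are smooth, compactly supported velocities, arbitrarily small in all the spaces $\dot B^{-1+3/p}_{p,r}$, $1\le p\le\infty$, under which a flat surface folds over and touches itself in an arbitrarily short time. Hence the small data theorems of Fujita–Kato, Kato and Koch–Tataru are false for a fluid with a free surface. Breakdown also occurs in every smooth bounded domain, with or without surface tension, after an arbitrarily small critical perturbation of any smooth admissible velocity.

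## 1. Introduction and Main Results

We study in which sense the initial velocity of a viscous incompressible fluid must be small for its free surface to remain regular. With unit viscosity and density, the domain $\Omega(t)\subset\mathbb R^3$, the velocity $u$ and the pressure $\mathsf p$ satisfy

$$
\begin{cases}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla \mathsf p=0,\quad \operatorname{div}u=0&\text{in }\Omega(t),\\
(2Du-\mathsf p)\nu=-\sigma\kappa\nu,\quad V=u\cdot\nu&\text{on }\partial\Omega(t),\\
\Omega(0)=\Omega,\quad u(0)=u_0 .
\end{cases}\tag{1.1}
$$

Here $Du$ is the symmetric gradient, $\nu$ the outer normal, $V$ the normal speed, $\kappa$ the sum of the principal curvatures (positive for a ball), and $\sigma\ge0$ the surface tension. The theory of (1.1) goes back to Solonnikov [So] and Beale [Be].

A norm is *critical* if it is invariant under $u\mapsto u_\lambda=\lambda^{-1}u(\cdot/\lambda)$. In $\mathbb R^3$, data that are small in $\dot H^{1/2}$, $L^3$, $\dot B^{-1+3/p}_{p,\infty}$ ($p<\infty$) or $BMO^{-1}$ have global smooth solutions [FK], [Ka], [Ca], [KT]. Ill-posedness appears at the end-point $p=\infty$ [BP].

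For (1.1), the critical results known to us rest on maximal $L^1$-regularity, which gives $\nabla u\in L^1_tL^\infty_x$. Ogawa and Shimizu [OS1] established this estimate for parabolic problems with inhomogeneous boundary data, with a view to applications in fluid mechanics. It requires Besov spaces with summability index $1$, and so excludes all four spaces above. We show that this restriction belongs to the free boundary problem itself.

For an immersion $X:\overline\Omega\to\mathbb R^3$ put $J=\det\nabla X$ and $\nabla_Xv=\nabla v(\nabla X)^{-1}$. Let $D_Xv$ and $\operatorname{div}_Xv$ be the symmetric part and the trace of $\nabla_Xv$, and let
$$\Sigma_X(v,q)=(2D_Xv-q)\operatorname{cof}\nabla X .$$
The Lagrangian form of (1.1) is

$$
\begin{cases}
\partial_tX=v,\quad J\partial_tv=\operatorname{div}\Sigma_X(v,q),\quad \operatorname{div}_Xv=0&\text{in }\Omega,\\
(2D_Xv-q)\nu_X=-\sigma\kappa\nu_X&\text{on }\partial\Omega,
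\end{cases}\tag{1.2}
$$

with $(X,v)(0)=(\mathrm{id},u_0)$. Here $\nu_X$ and $\kappa$ are the normal and the curvature of $X|_{\partial\Omega}$.

*Definition.* A solution of (1.2) on $[0,T]$ is *regular* if
$$v\in L^2(0,T;H^3),\qquad \partial_tv,\ \nabla q\in L^2(0,T;H^1),\qquad q\in L^2(0,T;L^6).$$
It is a regular solution of (1.1) as long as $X(t)$ is injective on $\overline\Omega$. An immersion *overlaps* if it takes the same value at two distinct interior points. The set $\mathcal C(\Omega)$ of *admissible data* consists of the divergence-free $u\in C_c^\infty(\mathbb R^3)$ for which $Du\,\nu$ is normal to $\partial\Omega$.

### 1.1. The half-space

Let $\mathbb H=\{y_3>0\}$. The following result is due to Danchin–Hieber–Mucha–Tolksdorf and to Ogawa–Shimizu. The range of $p$ is that of Shibata–Watanabe.

**Proposition 1.1** ([DHMT], [OS2], [SW]). *Let $\Omega=\mathbb H$, $\sigma=0$ and $2<p<6$. If $u_0$ is divergence-free and small in $\dot B^{-1+3/p}_{p,1}(\mathbb H)$, then (1.2) has a unique global solution with $\partial_tv,\nabla^2v,\nabla q\in L^1(\mathbb R_+;\dot B^{-1+3/p}_{p,1})$, and every $X(t)$ is a diffeomorphism onto its image.*

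Our main result is the following.

**Theorem 1.2** (Splash from small critical data). *Let $\Omega=\mathbb H$, $\sigma=0$, $1<r\le\infty$ and $\varepsilon>0$. There are $T_*\in(0,\varepsilon)$ and $u_0\in\mathcal C(\mathbb H)$, supported in $B_\varepsilon(0)$, with*
$$\|u_0\|_{\dot B^2_{1,r}(\mathbb R^3)}<\varepsilon$$
*and the following property. Problem (1.2) has a unique regular solution on every interval $[0,T]$, the map $X(t)$ is injective on $\overline{\mathbb H}$ for $t<T_*$, and $X(T_*)$ takes the same value at two distinct boundary points.*

**Remarks.** (i) The space $\dot B^2_{1,r}$ embeds into $\dot B^{-1+3/p}_{p,r}$ for all $p\ge1$. For $r\le2$ it embeds into $\dot H^{1/2}\subset L^3\subset BMO^{-1}$. The data are small in all these spaces at once.

(ii) On bounded time intervals a regular solution belongs to the class of Proposition 1.1. That proposition therefore becomes false, for every $p$, if the index $1$ is replaced by any $r>1$.

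(iii) Splash singularities for (1.1) were constructed by Castro–Córdoba–Fefferman–Gancedo–Gómez-Serrano [CCFGG], by Coutand–Shkoller [CS2] and, for $\sigma>0$, by Giga–Gu [GG]. These constructions start from domains that nearly touch themselves. Theorem 1.2 starts arbitrarily close to the flat state of rest, in a norm that rescaling does not change.

### 1.2. Curved surfaces and surface tension

For a smooth bounded domain, $\sigma>0$ and admissible data, a unique regular solution exists for a short time [CS1]. Neither the shape of the domain nor surface tension restores the critical theory.

**Theorem 1.3** (Arbitrary domains). *Let $\Omega$ be $\mathbb H$ or a bounded $C^\infty$ domain. Let $\sigma\ge0$, $u_*\in\mathcal C(\Omega)$, $x_0\in\partial\Omega$, $1<r\le\infty$ and $\varepsilon>0$. There are $T<\varepsilon$ and $u_0\in\mathcal C(\Omega)$ with*
$$\operatorname{supp}(u_0-u_*)\subset B_\varepsilon(x_0),\qquad \|u_0-u_*\|_{\dot B^2_{1,r}(\mathbb R^3)}<\varepsilon,$$
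*such that (1.1) has no regular solution on $[0,T]$. More precisely, every regular solution of (1.2) on $[0,T]$ overlaps at time $T$.*

In particular, a spherical drop with surface tension can be made to break down by a velocity that is arbitrarily small in $\dot H^{1/2}$.

Two ideas in the proof come from earlier work. Bourgain and Li [BL] superposed many scales to obtain a large Lagrangian deformation from a small critical norm, for the Euler equations. Our planar solution is built by the conformal mapping method of Hopper [Ho] and Richardson [Ri], with the conserved quantities described by Cummings–Howison–King [CHK].

Section 2 reduces Theorem 1.2 to four propositions. Sections 3 and 4 contain the estimates for the stationary and the time-dependent problems. The propositions are proved in Sections 5 and 6, and Theorem 1.3 in Section 7.

We write $y=(y',y_3)$, and $\|\cdot\|_p$, $\|\cdot\|_{3,1}$ for the Lebesgue and Lorentz norms. We set $E^m=\{g\in L^6:\nabla g\in H^{m-1}\}$. On $\mathbb H$ its norm is equivalent to $\|\nabla g\|_{H^{m-1}}$. We fix a radial cut-off $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\chi_R=\chi(\cdot/R)$. The matrix $B=J^{-1}\nabla X$ satisfies Piola's identity $J\operatorname{div}_X(B\psi)=\operatorname{div}\psi$.

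Finally, let $u\in C_c^\infty$ be divergence-free and let $\tau$ be the tangential part of $2Du\,\nu$. Let $d$ be the signed distance to $\partial\Omega$, with $\nabla d=\nu$, and extend $\tau,\nu$ constantly along normals. For small $\rho$,
$$u+\operatorname{curl}\big(\tfrac12d^2\chi(d/\rho)\,\nu\times\tau\big)\in\mathcal C(\Omega),\tag{1.3}$$
because the added field is $-d\,\tau+O(d^2)$.

## 2. Reduction to a compression flow and outline of the proof

Until Section 7 we take $\Omega=\mathbb H$, $\sigma=0$ and $\mathcal C=\mathcal C(\mathbb H)$. We may assume $1<r\le2$. On $\dot B^2_{1,r}$ we use the dilation invariant norm
$$\|u\|^r=\int_0^\infty\big(\ell^{-2}\|\phi(\ell|\nabla|)u\|_{L^1(\mathbb R^3)}\big)^r\frac{d\ell}\ell ,$$
where $\phi$ is a Littlewood–Paley bump. A dilation translates the integrand in $\log\ell$, so
$$\limsup_{\lambda\to\infty}\|u+\varphi_\lambda\|^r\le\|u\|^r+\|\varphi\|^r .\tag{2.1}$$

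The mechanism is as follows. A small velocity at scale $\lambda$ dies out in a time of order $\lambda^2$ and leaves a displacement behind. A much smaller dent in the surface feels only the linear part of this displacement, and responds without inertia. Thus $N$ velocities of size $1/N$ at widely separated scales compress the dent by a fixed factor, although the norm of their sum is $O(N^{1/r-1})$. We shall find an arbitrarily shallow dent that closes over itself under such a compression.

### 2.1. The compression flow

Let $\mathcal X$ be the space of continuous functions on $\overline{\mathbb H}$ that vanish at infinity and have $\|g\|_{\mathcal X}=\|\nabla g\|_{3,1}<\infty$. Since $\|g\|_\infty\le C\|g\|_{\mathcal X}$, it is an algebra, and it acts on $E^1$ by multiplication. Let $\mathcal E$ be the space of vector fields $Z$, modulo constants, with $\nabla Z\in\mathcal X$. We have $E^3\subset\mathcal E$, and $C_c^\infty(\overline{\mathbb H})$ is dense in $\mathcal X$ and in $\mathcal E$. The dilation $Z^\lambda=\lambda Z(\cdot/\lambda)$ is an isometry of $\mathcal E$.

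Let $\Pi Z$ be the harmonic field with the same trace as $Z$. By the theory of the Dirichlet problem, $\Pi$ is a bounded projection on $\mathcal E$ and on $E^3$. Let $\mathcal I$ be the connected component of $\mathrm{id}$ in the open set $\{X\in\mathrm{id}+\mathcal E: J>0\text{ on }\overline{\mathbb H}\}$.

For $X\in\mathcal I$ consider the Stokes system
$$-\operatorname{div}(\Sigma_X(v,q)+F)=f,\quad \operatorname{div}_Xv=g\ \text{ in }\mathbb H,\qquad(\Sigma_X(v,q)+F)e_3=0\ \text{ on }\partial\mathbb H .\tag{2.2}$$
By Lemma 3.3 below, it has a unique solution in $\mathcal E\times\mathcal X$ for $f\in L^{3,1}$ and $F,g\in\mathcal X$. Denote by $S_Xf$ the velocity with data $(f,0,0)$. Put
$$M=\operatorname{diag}(-1,-1,2),\qquad P=\operatorname{diag}(1,1,0),\qquad F_X=-6P(\operatorname{cof}\nabla X-I),$$
and let $(w_X,\pi_X)$ be the solution with data $(0,F_X,0)$. Since $\Sigma_X(MX,4)=F_X-6P$ and $Pe_3=0$, the pair $(MX+w_X,4+\pi_X)$ solves (2.2) with zero data. It is the stress-free Stokes flow with gradient $M$ at infinity.

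The *compression flow* is the ordinary differential equation
$$\partial_sZ=\mathcal G(Z):=\Pi\big(3Z_3e_3+w_{\mathrm{id}+Z}\big),\qquad X=\mathrm{id}+Z\in\mathcal I .\tag{2.3}$$
On $\partial\mathbb H$ we have $\mathcal G(Z)=(MX+w_X)+X$. So (2.3) moves the surface with the Stokes velocity and magnifies it by $e^s$. The map $\mathcal G$ is smooth by Lemma 3.3.

### 2.2. Final states and their cost

A *relabelling* is a diffeomorphism $\Theta$ of $\overline{\mathbb H}$ joined to the identity by a smooth, compactly supported isotopy. Composition with $\Theta$ preserves regular solutions of (1.2). In all of them $J$ is independent of time.

We call $X\in\mathcal I$ a *final state* of $u_0\in\mathcal C$ if, for some relabelling $\Theta$, there is a global regular solution starting from $(\Theta,u_0\circ\Theta)$ with
$$\|X(t)-X\|_{\mathcal E}+\|v(t)\|_{3,1}\to0\qquad(t\to\infty).$$
Define the lower semicontinuous function
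$$\operatorname{cost}(X)=\lim_{\rho\downarrow0}\ \inf\big\{\|u_0\|^r:\ u_0\text{ has a final state within distance }\rho\text{ of }X\big\}.$$

**Proposition 2.1** (Adding one scale). *For each compact $\mathcal K\subset\mathcal I$ there is $\rho>0$, and for each $\varphi\in\mathcal C$ there are $\varepsilon_0,C>0$ depending only on $\mathcal K$ and $\varphi$, with the following property. Let $X$ be a final state of $u_0$ with $\operatorname{dist}(X,\mathcal K)<\rho$, and let $0<\varepsilon\le\varepsilon_0$. Then for all sufficiently large $\lambda$ the datum $u_0+\varepsilon\varphi_\lambda$ has a final state $X'$ with*
$$\|X'-X-\varepsilon S_X\varphi_\lambda\|_{\mathcal E}\le C\varepsilon^2 .$$

**Proposition 2.2** (Compression costs nothing). *The function $\operatorname{cost}(\mathrm{id}+Z(s))$ is non-increasing along solutions of (2.3).*

**Proposition 2.3** (Shallow dents). *Let $h=\Pi h\in\mathcal E$ and $\eta>0$. For small $\delta>0$ there is $Z_\delta$ with $\|Z_\delta-\delta h\|_{\mathcal E}\le\eta\delta$ and $\operatorname{cost}(\mathrm{id}+Z_\delta)\le C(h,\eta)\delta^r$.*

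**Proposition 2.4** (Overlap). *There are $h=\Pi h\in\mathcal E$ and $\eta>0$ such that, for all small $\delta>0$, every solution of (2.3) starting within distance $\eta\delta$ of $\delta h$ reaches an overlapping immersion.*

**Proof of Theorem 1.2.** Propositions 2.2–2.4 give overlapping immersions of arbitrarily small cost. By the Brouwer degree, overlap persists under locally uniformly small perturbations. Hence there is $u_0\in\mathcal C$ of arbitrarily small norm with an overlapping final state. Undo the relabelling. The solution starting from $(\mathrm{id},u_0)$ is global, is unique by Lemma 4.1, and overlaps at some finite time $T$.

The map $t\mapsto X(t)-\mathrm{id}$ is continuous in $E^3$. So on $[0,T]$ two distinct points with the same image lie in a fixed bounded set and at least a fixed distance apart. The set of times at which $X(t)$ is not injective is therefore closed. Let $T_*>0$ be its least element. If one of two identified points were interior, $X(T_*)$ would overlap, and so would $X(t)$ for some $t<T_*$. Thus both lie on the boundary. A dilation makes $T_*$ and the support of $u_0$ small without changing the norm. ∎

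## 3. The Stokes system on an immersed half-space

**Lemma 3.1.** *Let $X$ be a $C^1$ immersion with $J\ge1/K$, $|\nabla X|\le K$ and $|\nabla^2X|\le K/y_3+\omega$, where $\|\omega\|_3\le K$. Then $\|\nabla v\|_2\le C(K)\|D_Xv\|_2$ for $v\in E^1$. For $f\in L^{6/5}$ and $F,g\in L^2$, system (2.2) has a unique weak solution in $E^1\times L^2$, bounded by $C(K)$ times the data.*

*Proof.* Given $g\in L^2$, choose $\psi\in E^1$ with zero trace, $\operatorname{div}\psi=Jg$ and $\|\nabla\psi\|_2\le C\|g\|_2$ [Ga, Chapter IV]. Then $\varphi=B\psi$ satisfies $\operatorname{div}_X\varphi=g$, and $\|\nabla\varphi\|_2\le C\|g\|_2$ by the inequalities of Hardy and Sobolev.

Take for $g$ an entry of $\nabla_Xv$. The identity $\partial_k\partial_jv_i=\partial_kD_{ij}+\partial_jD_{ik}-\partial_iD_{jk}$ holds for the derivatives $\nabla_X$, since $X$ is locally a change of variables. It gives
$$\int Jg^2=\int Jg\operatorname{div}_X\varphi\le C\|D_Xv\|_2\|g\|_2 .$$
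This is Korn's inequality. The rest follows from the Lax–Milgram theorem and the surjectivity of $\operatorname{div}_X$. ∎

Let $\mathfrak A=W^{2,\infty}+H^2$. This is an algebra of multipliers of $H^1$ and $H^2$.

**Lemma 3.2.** *Let $J\ge1/K$ and $\|\nabla X\|_{\mathfrak A}\le K$. A weak solution of (2.2) with $\nabla v\in L^2$ and $q\in L^2_{\rm loc}(\overline{\mathbb H})$ satisfies, for $m=1,2$,*
$$\|(\nabla^2v,\nabla q)\|_{H^{m-1}}+\|q\|_{L^2(\partial\mathbb H)}\le C(K)\big(\|f\|_{H^{m-1}}+\|(F,g)\|_{H^m}+\|\nabla v\|_2\big).$$
*For $m=1$ a bound on $\nabla X-I$ in $W^{1,4}$ may replace the bound in $\mathfrak A$. The same holds in uniformly smooth domains.*

This is the classical local regularity theory [ADN]. On balls where $\nabla X$ is nearly constant, (2.2) is a perturbation of the Stokes system. Terms with differentiated coefficients are absorbed by the Sobolev and interpolation inequalities. The weak formulation bounds the local $L^2$ norm of $q$, modulo its mean on interior balls. One then squares and sums over the balls.

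We also need estimates without lower order terms.

**Lemma 3.3.** *Let $X\in\mathcal I$.*

(a) *For $f\in L^{3,1}$ and $F,g\in\mathcal X$, system (2.2) has a unique solution in $\mathcal E\times\mathcal X$. The solution operator is bounded and depends smoothly on $X$.*

(b) *A solution with $\nabla v,q,F,g\in E^1$ satisfies $\|(\nabla^2v,\nabla q)\|_2\le C\|(f,\nabla F,\nabla g)\|_2$.*

(c) *If $X-\mathrm{id}\in E^3$, a solution in $E^3\times E^2$ with $F=0$ and $g=0$ satisfies*
$$\|\nabla^3v\|_2\le C\big(\|\nabla f\|_2+\|\nabla^3X\|_2\|f\|_{3,1}\big).$$

*The constants are locally uniform in $X\in\mathcal I$ and invariant under $X\mapsto X^\lambda$.*

*Proof.* Let $(\mathcal Z,\mathcal Y)$ be $(\mathcal X,L^{3,1})$ or $(E^1,L^2)$. Consider
$$\mathcal L_X(v,q)=\big(-\operatorname{div}\Sigma_X,\ \operatorname{div}_Xv,\ \Sigma_Xe_3|_{\partial\mathbb H}\big)$$
as an operator from $\{\nabla v\in\mathcal Z\}\times\mathcal Z$ to $\mathcal Y\times\mathcal Z\times\operatorname{tr}\mathcal Z$. It depends smoothly on $X$. For $X=\mathrm{id}$ it is an isomorphism, by the homogeneous $L^p$ estimates for the explicit half-space solution [ADN] and real interpolation.

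*Injectivity.* Let $\mathcal L_X(v,q)=0$. For large $R$ the map $\tilde X=\mathrm{id}+(1-\chi_R)(X-X(0)-\mathrm{id})$ is close to $\mathrm{id}$ in $\mathcal E$. The pair $(1-\chi_{4R})(v,q)$ solves (2.2) for $\tilde X$ with compactly supported data. The Neumann series around the flat problem converges both in the present class and in the class of Lemma 3.1. Hence $\nabla v,q\in L^2$, and Lemma 3.1 gives $\nabla v=0$, $q=0$.

*Lower bound.* Suppose that $(v_k,q_k)$ has norm one and $\mathcal L_X(v_k,q_k)\to0$. Normalize $v_k$ to have mean zero on a fixed half-ball. By injectivity and compactness, $v_k,\nabla v_k,q_k\to0$ locally in $\mathcal Y$.

Cover $\overline{\mathbb H}$ by the exterior of a large ball and finitely many small balls. Choose them so that, on each set, $\nabla X$ agrees with a constant matrix plus a function that is small in $\mathcal X$. This is possible because $\nabla X$ is continuous and the $L^{3,1}$ norm is absolutely continuous. Apply the constant coefficient estimate to each piece of a partition of unity. The commutators tend to zero, so $(v_k,q_k)\to0$, a contradiction.

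This proves (b). Since $\mathcal I$ is connected, the method of continuity proves (a).

For (c), apply (b) to $\partial_i(v,q)$, $i=1,2$. The gradients of the resulting $F$ and $g$ are bounded in $L^2$ by
$$C\big(\|\nabla^3X\|_2+\|\nabla^2X\|_3\|\nabla^2X\|_6\big)\|(\nabla v,q)\|_\infty+C\|\nabla^2X\|_6\|(\nabla^2v,\nabla q)\|_3 .$$
By (a), this is at most $C\|\nabla^3X\|_2\|f\|_{3,1}$. The remaining derivatives $\partial_3^3v$ and $\partial_3^2q$ are obtained algebraically from the differentiated equations. ∎

## 4. Estimates for the time-dependent problem

We remove the moving divergence constraint by the Piola transform, as in [IW]. Let $\mathcal H$ and $\mathcal V$ be the spaces of divergence-free fields in $L^2$ and $H^1$, with no boundary condition. For $v=Bz$, the weak form of (1.2) is
$$m(z',\psi)+e(z,\psi)=0\qquad(\psi\in\mathcal V),\tag{4.1}$$
where a prime denotes $\partial_t$ and
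$$m(z,\psi)=\int JBz\cdot B\psi,\qquad e(z,\psi)=\int J\big(2D_X(Bz):D_X(B\psi)+B'z\cdot B\psi\big).$$
Its time derivative is
$$\tfrac d{dt}m(z',\psi)+e(z',\psi)=-e'(z,\psi).\tag{4.2}$$

Let $\mathsf M$ be the operator on $\mathcal H$ defined by $m$. Computing $\mathsf M\psi$ or $\mathsf M^{-1}\psi$ amounts to solving a scalar Dirichlet problem, so both operators are bounded on $\mathcal V$ by $H^2$ regularity. They are then bounded on $\mathcal V'$ by duality. Consequently, a solution $z'\in L^2\mathcal V$ of (4.2) with right side in $L^2\mathcal V'$ has $z''\in L^2\mathcal V'$ and $z'\in C\mathcal H$, and it may be used as a test function [LM].

### 4.1. Local solutions

The next lemma does not involve $\|v_0\|_2$. This matters because $\varphi_\lambda\to0$ in $E^2$, whereas $\|\varphi_\lambda\|_2\to\infty$.

**Lemma 4.1.** *Let $X_0\in\mathrm{id}+E^3$ and $v_0\in H^2$, with $\operatorname{div}_{X_0}v_0=0$ and zero tangential stress. Suppose that $J\ge1/K$ and $\|X_0-\mathrm{id}\|_{E^3}+\|v_0\|_{E^2}\le K$. Then (1.2) has a unique regular solution with this initial state on an interval $[0,T(K)]$. It is a Lipschitz function of $(X_0,v_0)$, measured in $E^3\times E^2$, with respect to the norm*
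$$[v]=\|v\|_{L^2E^3}+\|v\|_{L^\infty E^2}+\|\partial_tv\|_{L^2H^1}.$$

*Proof.* Take $\tilde v$ with $\tilde v(0)=v_0$ and $[\tilde v]\le R$. Put $X=X_0+\int_0^t\tilde v$, so that $\|X-X_0\|_{E^3}\le T^{1/2}R$. We solve the linear problem (4.1) for this $X$. Interpolation gives
$$\|B'\|_{L^\infty H^1}+\|B'\|_{L^4L^\infty}+\|\nabla B'\|_{L^4L^3}+\|B''\|_{L^2L^2}\le C(R),$$
and $\|B'\|_{L^\infty L^3}\le C(K)+C(R)T^{1/4}$. Moreover
$$|e'(z,\psi)|\le C(R)\|\nabla z\|_2\big((\|B'\|_\infty+\|\nabla B'\|_3)\|\psi\|_{H^1}+\|B''\|_2\|\psi\|_3\big).$$
Hence
$$\int_0^T|e'(z,\psi)|\,dt\le C(R)T^{1/4}\|\nabla z\|_{L^\infty L^2}\|\psi\|_{L^\infty L^2\cap L^2H^1}.\tag{4.3}$$

Let $z_0=B(0)^{-1}v_0$, and let $q_0\in H^1$ extend the normal stress $2D_{X_0}v_0\,\nu_{X_0}\cdot\nu_{X_0}$. Then $\Sigma_{X_0}(v_0,q_0)e_3=0$ on the boundary, and integration by parts gives $|e(z_0,\psi)|\le C(K)\|\psi\|_2$. So (4.1) determines $z'(0)\in\mathcal H$.

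By Lemma 3.1, $e$ is coercive on $\mathcal V$ up to an $L^2$ term. Galerkin's method, together with an iteration based on (4.3), solves (4.2) with $z=z_0+\int_0^tz'$. For $T\le T(K,R)$ it gives $\|z'\|_{L^\infty L^2\cap L^2H^1}\le C(K)$. The same bound holds for $\partial_tv=Bz'+B'z$. Integration in time recovers (4.1).

Let $\Delta_D$ be the Dirichlet Laplacian. Testing with $B\nabla\Delta_D^{-1}g$, $g\in L^2\cap L^{6/5}$, produces a pressure $q\in L^2+L^6$. Lemma 3.2 with $f=-J\partial_tv$ now gives $q\in L^2E^2$ and $[v]\le C(K)$. We take this constant as $R$.

For two inputs, denote differences by $\delta$. Then $\delta z'$ solves (4.2) with the additional right side
$$-\langle\delta\mathsf M\,z_2''+\delta\mathsf M'z_2',\psi\rangle-\delta e(z_2',\psi)-\delta e'(z_2,\psi).$$
The norm of $\delta\mathsf M$ on $\mathcal V'$ is at most $CT^{1/2}[\delta\tilde v]$, and the other terms are bounded as in (4.3). Applying Lemma 3.2 to the difference, we obtain $[\delta v]\le C(R)T^{1/4}[\delta\tilde v]$. If the initial states differ, their distance times $C(R)$ is added on the right. The contraction principle proves all the assertions. ∎

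### 4.2. Smoothing

For a regular solution put
$$G=\nabla_Xv,\qquad a=\partial_tv,\qquad b=a-Gv=Bz',\qquad n=\|v\|_\infty+\|G\|_3 .$$
We have $\partial_t(B\psi)=GB\psi$ and $\partial_tG=\nabla_Xb+(v\cdot\nabla_X)G$. Taking $\psi=z'$ in (4.1) gives
$$\frac d{dt}\int J|D_Xv|^2+\int J|a|^2\le Cn\|G\|_2\big(\|a\|_2+\|\nabla G\|_2\big).\tag{4.4}$$
Taking $\psi=z'$ in (4.2) produces error terms bounded pointwise by a multiple of
$$|\nabla b|\big(|v||b|+|v||\nabla G|+|G|^2\big)+|b|\big(|G||a|+|G||\nabla G|+|v|^2|\nabla G|\big).$$
Therefore
$$\frac d{dt}\int J|b|^2+4\int J|D_Xb|^2\le Cn\|b\|_{E^1}\big(\|a\|_2+\|b\|_2+\|G\|_{E^1}\big)+Cn^2\|\nabla G\|_2\|b\|_2 .\tag{4.5}$$
The constants depend only on the bounds for $\nabla X$ and $1/J$.

**Lemma 4.2.** *Let $\mathcal U\subset\mathcal I$ be a set on which the constants of Lemmas 3.1 and 3.3 are uniform. There are $k_0,C>0$ with the following property. Let $\tau<T\le2\tau$ and $k\le k_0$. Suppose that a regular solution has $X(t)\in\mathcal U$ on $[\tau/4,T)$ and $\int_{\tau/4}^T\|\nabla v\|_2^2\le k^2\tau^{1/2}$. Then*
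$$\sup_{[\tau,T)}\big(\tau^{1/4}\|\nabla v\|_2+\tau^{3/4}\|a\|_2\big)+\tau^{3/4}\|\nabla a\|_{L^2(\tau,T;L^2)}+\int_\tau^T\|a\|_{3,1}\,dt\le Ck .$$

*Proof.* By scaling let $\tau=1$. Put $\alpha=\|a\|_2$ and $\gamma=\|\nabla v\|_2$. Lemma 3.3(b) gives $\|G\|_{E^1}\le C\alpha$ and $n\le C(\alpha\gamma)^{1/2}$. So (4.4) becomes
$$\frac d{dt}\int J|D_Xv|^2+c\alpha^2\le C\gamma^6 .$$
Start from a time in $[1/4,1/2]$ at which $\gamma\le2k$. By Korn's inequality, $\gamma\le Ck$ on $[1/2,T)$ and $\int_{1/2}^T\alpha^2\le Ck^2$.

Since $\|a-b\|_2\le C\alpha^{1/2}\gamma^{3/2}$, the quantities $\alpha+k^3$ and $\|b\|_2+k^3$ are comparable. So (4.5) becomes
$$\frac d{dt}\int J|b|^2+c\|\nabla b\|_2^2\le C\alpha\gamma\big(\|b\|_2^2+k^6\big).$$
Apply Gronwall's lemma from a time in $[1/2,1]$ at which $\|b\|_2\le Ck$. Finally use $\|\nabla a\|_2\le\|\nabla b\|_2+Cn\alpha$ and $\|a\|_{3,1}\le C\|a\|_2^{1/2}\|\nabla a\|_2^{1/2}$. ∎

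## 5. Superposition of scales

### 5.1. Proof of Proposition 2.1

Choose $\rho$ so that, on the $3\rho$-neighbourhood $\mathcal U$ of $\mathcal K$, the constants of Lemmas 3.1 and 3.3 are uniform and $X\mapsto S_X$ has bounded derivative. Below, $C$ depends only on $\mathcal K$ and $\varphi$.

Let $(\bar X,\bar v)$ be the solution starting from $(\Theta,u_0\circ\Theta)$ that converges to $X$. Put $C_0=1+\|u_0\|_2$. The energy identity gives $\int J|\bar v|^2\le\|u_0\|_2^2$. Choose $t_0$ such that
$$C_0t_0^{-1/4}+\|\bar X(t)-X\|_{\mathcal E}+\|\bar v(t)\|_{3,1}\le\varepsilon^2\qquad(t\ge t_0).$$

Let $U=\varepsilon\varphi_\lambda$, and let $(Y,v)$ be the solution starting from $(\Theta,(u_0+U)\circ\Theta)$. As $\lambda\to\infty$, $U\to0$ in $E^2\cap W^{1,\infty}$. By Lemma 4.1 the new solution exists beyond time $4t_0$, and uniformly on $[0,4t_0]$,
$$\|Y-\bar X\|_{E^3}+\|v-\bar v-U\|_{H^1}\to0 .\tag{5.1}$$
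For the second term we integrated $\partial_t(v-\bar v)$ and used that $\Theta=\mathrm{id}$ outside a compact set. Let $[t_0,T^*)$ be the maximal interval on which the solution exists and $\|Y(t)-X\|_{\mathcal E}<2\rho$.

*Dissipation.* With $B=J^{-1}\nabla Y$, the field $\hat v=v-BU$ satisfies $\operatorname{div}_Y\hat v=0$. Hence
$$\frac12\frac d{dt}\int J|\hat v|^2+2\int JD_Yv:D_Y\hat v=-\int(\nabla v\,U)\cdot\hat v .\tag{5.2}$$
We have $\|\nabla(BU)\|_2\le C\|\nabla U\|_2\le C\varepsilon\lambda^{-1/2}$. The right side is at most $C\|U\|_3\|\nabla v\|_2\|\nabla\hat v\|_2$, and $\|U\|_3\le C\varepsilon$. For small $\varepsilon$, Korn's inequality gives
$$\frac d{dt}\int J|\hat v|^2+c\|\nabla v\|_2^2\le C\varepsilon^2/\lambda .$$
By (5.1), for large $\lambda$ we have $\|\hat v(t_0)\|_2\le CC_0$ and $\|v(t_0)\|_2\le C(C_0+\varepsilon\lambda^{1/2})$. Combining the last inequality with the ordinary energy identity, we obtain
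$$\int_{t_0}^t\|\nabla v\|_2^2\le C\big(C_0^2+\varepsilon^2\min(t/\lambda,\lambda)\big)\qquad(t<T^*).$$

*Global existence.* Lemma 4.2 applies at each $\tau=2^j\cdot4t_0<T^*$, $j\ge0$, with
$$k(\tau)=CC_0\tau^{-1/4}+C\varepsilon\min(\tau/\lambda^2,\lambda^2/\tau)^{1/4}.$$
These numbers sum to at most $C\varepsilon$. Since $v=-S_Y(Ja)$ in $\mathcal E$,
$$\int_{4t_0}^{T^*}\big(\|a\|_{3,1}+\|v\|_{\mathcal E}\big)dt\le C\varepsilon,\qquad\|Y(t)-X\|_{\mathcal E}\le C\varepsilon<\rho .\tag{5.3}$$
Suppose $T^*<\infty$. Lemmas 4.2 and 3.3(b) bound $v$ in $L^\infty E^2$. Lemma 3.3(c) and Gronwall's lemma bound $Y-\mathrm{id}$ in $L^\infty E^3$. Lemma 4.1 then continues the solution, which contradicts maximality. So $T^*=\infty$.

*The final state.* By (5.3), $Y(t)$ has a limit $X'\in\mathcal I$, and $v(t)$ has a limit in $L^{3,1}$. The latter is zero because $\|\nabla v(t)\|_2\to0$. Again by (5.3),
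$$X'-Y(4t_0)=-\int_{4t_0}^\infty S_{Y(t)}(J\partial_tv)\,dt=S_X\big(Jv(4t_0)\big)+O(\varepsilon^2).$$
Since $J-1$ has compact support, (5.1) gives $\|Jv(4t_0)-U\|_{3,1}+\|Y(4t_0)-X\|_{\mathcal E}\le C\varepsilon^2$ for large $\lambda$. ∎

### 5.2. Two auxiliary lemmas

**Lemma 5.1.** *The cost is invariant under dilations and relabellings. If $X_0,X_1$ have the same trace and the segment joining them lies in $\mathcal I$, they have the same cost.*

*Proof.* If $X$ is a final state of $u_0$, so is $X\circ\Theta$, and $X^\lambda$ is a final state of $(u_0)_\lambda$. Composition with $\Theta$ is bounded on $\mathcal E$, with norm controlled by the bi-Lipschitz constant of $\Theta$ and by $\|\nabla^2\Theta\|_{3,1}$. This proves the first claim.

Approximate $X_0,X_1$ by $\tilde X_0,\tilde X_1\in\mathrm{id}+C_c^\infty(\overline{\mathbb H})$ with equal traces. For the difference, use a cut-off, odd reflection and mollification. Let $\tilde X_\tau$, $0\le\tau\le1$, be the segment joining them. The field $-(\nabla\tilde X_\tau)^{-1}(\tilde X_1-\tilde X_0)$ is smooth, has compact support and vanishes on the boundary. Its flow ends at a relabelling $\Theta$ with $\tilde X_1\circ\Theta=\tilde X_0$.

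The formula $\nabla\Theta=(\nabla\tilde X_1\circ\Theta)^{-1}\nabla\tilde X_0$ bounds the composition operator independently of the approximation. Thus $\Theta$ carries final states near $X_1$ to final states near $X_0$. Exchanging the roles of $X_0$ and $X_1$ completes the proof. ∎

**Lemma 5.2.** (a) *For $\Xi\in\mathcal C$ let $p_\Xi$ be the Poisson extension of the trace of $2\partial_3\Xi_3$, and put $f=-\Delta\Xi+\nabla p_\Xi$. Then $S_{\mathrm{id}}f=\Xi$, and $f$ lies in the $L^{3,1}$ closure of $\mathcal C$.*

(b) *$\Pi\mathcal C$ is dense in $\Pi\mathcal E$.*

(c) *Some $\Xi\in\mathcal C$ is tangent to $\partial\mathbb H$ and equals $My$ near the origin.*

*Proof.* (a) The first claim is immediate. The field $f$ is smooth, divergence-free and $O(|y|^{-3})$. Its vector potential $\psi=\int_0^1f(ty)\times ty\,dt$ is $O(|y|^{-1})$, so $\operatorname{curl}(\chi_R\psi)\to f$ in $L^{3,1}$. Extend $\chi_R\psi$ smoothly to $\mathbb R^3$ and use (1.3). The correction there is $O(\rho)$ in $L^\infty$.

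For the other two parts, note that $\Xi=(\partial_3\Psi,-\operatorname{div}'\Psi)$ is divergence-free for every $\Psi:\mathbb R^3\to\mathbb R^2$.

(b) Fields $h\in C_c^\infty(\overline{\mathbb H})$ with $\int_{\partial\mathbb H}h_3=0$ are dense in $\mathcal E$, because $R^{-2}\chi_Re_3\to0$ there. For such $h$ choose $\beta\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ with $\operatorname{div}'\beta=-h_3$. With $h$ evaluated at $(y',0)$, put
$$\Psi=\chi(y_3)\big(\beta+y_3h'-\tfrac12y_3^2\nabla'h_3\big).$$
Then $\Xi\in\mathcal C$ and $\Pi\Xi=\Pi h$.

(c) Take $\Psi=-\chi(y)y_3y'$, which is odd in $y_3$. ∎

### 5.3. Proof of Proposition 2.3

By Lemma 5.2 there is $\varphi\in\mathcal C$ with $\|\Pi S_{\mathrm{id}}\varphi-h\|_{\mathcal E}<\eta/2$. The identity is a final state of $0$. By Proposition 2.1 and a dilation, $\delta\varphi$ has a final state $\mathrm{id}+Z$ with $Z=\delta S_{\mathrm{id}}\varphi+O(\delta^2)$. Take $Z_\delta=\Pi Z$ and apply Lemma 5.1. ∎

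### 5.4. Proof of Proposition 2.2

Let $\Xi$ be the field of Lemma 5.2(c), and let $f$ be the associated force. We first show that, for $X=\mathrm{id}+Z\in\mathcal I$,
$$\|S_Xf_\lambda-(\Xi^\lambda+MZ+w_X)\|_{\mathcal E}\to0\qquad(\lambda\to\infty).\tag{5.4}$$
Write
$$\big(\Xi^\lambda+MZ+w_X,\ p_\Xi(\cdot/\lambda)+\pi_X\big)=(MX+w_X,\,4+\pi_X)+\big(\Xi^\lambda-My,\ p_\Xi(\cdot/\lambda)-4\big).$$
The first pair solves the homogeneous system for $X$. The second solves the flat system with force $f_\lambda$. Its velocity gradient and pressure have the form $\gamma(\cdot/\lambda)$, where $\gamma\in\mathbb R+\mathcal X$ is smooth and $\gamma(0)=0$.

The sum therefore solves (2.2) with force $f_\lambda$ and with $F,g$ made of products $c\,\gamma(\cdot/\lambda)$, where $c\in\mathcal X$ is fixed. These products tend to zero in $\mathcal X$. This is clear for $c\in C_c^\infty$, and follows in general by density. Lemma 3.3 gives (5.4).

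Now take a solution of (2.3) on $[s_0,s_1]$ with finite initial cost, and let $\mathcal K\subset\mathcal I$ be its orbit. Fix a small $\eta>0$ and $\varphi\in\mathcal C$ with $\|\varphi-f\|_{3,1}\le\eta$.

*Claim.* If $X=\mathrm{id}+Z$ has finite cost and lies in a small neighbourhood of $\mathcal K$ (independent of $\eta$), and if $\varepsilon\le\varepsilon_0(\eta)$, there is $\tilde Z$ with
$$\|\tilde Z-Z-\varepsilon\mathcal G(Z)\|_{\mathcal E}\le C\eta\varepsilon+C_\eta\varepsilon^2,\qquad\operatorname{cost}(\mathrm{id}+\tilde Z)\le\operatorname{cost}(X)+C_\eta\varepsilon^r .\tag{5.5}$$

After moving $X$ by at most $\varepsilon^2$, we may assume that it is a final state of a datum $u_0$ for which $\|u_0\|^r$ exceeds the original cost by at most $\varepsilon^2$. Put $\Phi=\mathrm{id}+\varepsilon\Xi$, which is a relabelling, and $\check Z=Z+\varepsilon(MZ+w_X)$. Let $\mathcal R$ denote any remainder bounded in $\mathcal E$ by $C\eta\varepsilon+C_\eta\varepsilon^2$.

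By Proposition 2.1 and (5.4), for large $\lambda$ the datum $u_0+\varepsilon\varphi_\lambda$ has a final state $\Phi^\lambda+\check Z+\mathcal R$. By (2.1), its cost obeys the bound in (5.5).

Relabel this state by $(\Phi^\lambda)^{-1}$. These compositions are uniformly bounded on $\mathcal E$. By the density of $C_c^\infty$, we have $\check Z\circ(\Phi^\lambda)^{-1}\to\check Z\circ(I+\varepsilon M)^{-1}$ as $\lambda\to\infty$. Then dilate by $(1-\varepsilon)^{-1}$. The result is
$$y+\frac1{1-\varepsilon}\check Z\Big(y',\frac{1-\varepsilon}{1+2\varepsilon}y_3\Big)+\mathcal R .$$
Since $(I+M)Z=3Z_3e_3$, it has the same trace as $\mathrm{id}+\tilde Z$, where $\tilde Z=Z+\frac\varepsilon{1-\varepsilon}\mathcal G(Z)+\mathcal R$. The gradients of both maps are uniformly close to that of one element of the compact set $\mathcal K$. So the segment between them lies in $\mathcal I$, and Lemma 5.1 proves the claim.

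Iterate (5.5) $N$ times with $\varepsilon=(s_1-s_0)/N$. This is Euler's scheme for (2.3) with a small error. By the discrete Gronwall lemma, the iterates stay within $C\eta+C_\eta\varepsilon$ of the solution. The cost increases in total by at most $C_\eta\varepsilon^{r-1}$, which tends to zero with $\varepsilon$ because $r>1$. Let $N\to\infty$, then $\eta\to0$, and use lower semicontinuity. ∎

## 6. An orbit from the flat surface to an overlapping one

### 6.1. The flow near the flat surface

For $Z\in C_c^\infty(\overline{\mathbb H})$, the linearization $(w,\pi)$ of $(w_{\mathrm{id}+Z},\pi_{\mathrm{id}+Z})$ at $0$ solves the flat Stokes system with $\Sigma_{\mathrm{id}}(w,\pi)e_3=(-6\nabla'Z_3,0)$. The solution is
$$w=(\nabla'\phi,0)+y_3\nabla\partial_3\phi,\qquad\pi=2\partial_3^2\phi,$$
where $\phi$ is harmonic and $\partial_3\phi=-3Z_3$ on the boundary. In particular $w_3=0$ there.

Thus $\mathcal G'(0)Z$ depends only on the trace of $Z_3$, and its third component has trace $3Z_3$. By density,
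$$\mathcal G'(0)=3Q,\qquad Q^2=Q=\Pi Q,$$
on $\mathcal E$ and on $E^3$. Here $\mathcal G$ is smooth near $0$ in $E^3$ by Lemmas 3.1 and 3.2.

**Lemma 6.1.** *Work in $\mathcal E$ or in $E^3$. Let $\hat Z$ be a $C^1$ curve on $(-\infty,0]$. Assume that $\mathcal G$ is defined, and $\|\mathcal G'-3Q\|\le Ke^{3s}$, on the ball of radius $e^{3s}/K$ about $\hat Z(s)$. Put*
$$d(s)=\int_{-\infty}^se^{-3\tau}\|\partial_\tau\hat Z-\mathcal G(\hat Z)\|\,d\tau .$$
*There are $c,C>0$, depending only on $K$, such that the following hold.*

(a) *If $d(0)\le c$, then (2.3) has a solution on $(-\infty,0]$ with $\|Z(s)-\hat Z(s)\|\le Ce^{3s}d(s)$.*

(b) *If $d=0$, $\eta\le c$ and $\|Z(s_0)-\hat Z(s_0)\|\le\eta e^{3s_0}$, then the solution exists on $[s_0,0]$ and $\|Z(0)-\hat Z(0)\|\le C\eta$.*

*Proof.* The equation for $Y=e^{-3s}(Z-\hat Z)$ is
$$\partial_sY=-3(1-Q)Y+\mathcal N(s,Y)-e^{-3s}\big(\partial_s\hat Z-\mathcal G(\hat Z)\big).$$
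Here $\mathcal N(s,0)=0$, and $\mathcal N(s,\cdot)$ has Lipschitz constant $Ke^{3s}$ on $\|Y\|\le1/K$. This constant is integrable on $(-\infty,0]$, and the semigroup $Q+e^{-3s}(1-Q)$ is bounded for $s\ge0$. Picard iteration in Duhamel's formula, started at $-\infty$ or at $s_0$, and Gronwall's lemma give both statements. ∎

### 6.2. An explicit planar solution

Put $\zeta=y_3+iy_1$, and identify a vector $(x_1,0,x_3)$ with $x_3+ix_1$.

**Lemma 6.2.** *There are $Z^0,w^0,\pi^0$, smooth in $(\mu,y)\in[0,1]\times\overline{\mathbb H}$, independent of $y_2$ and zero at $\mu=0$, with the following properties.*

1. *$Z^0$ is harmonic. The map $X^0=\mathrm{id}+Z^0$ is an immersion for every $\mu$, and it overlaps for $\mu=1$.*
2. *$(w^0,\pi^0)$ solves (2.2) for $X^0$ with data $(0,F_{X^0},0)$.*
3. *$3\mu\partial_\mu Z^0=3Z^0_3e_3+w^0$ on $\partial\mathbb H$.*
4. *$|\partial_\mu^j\nabla^k(Z^0,w^0)|+\langle\zeta\rangle|\partial_\mu^j\nabla^k\pi^0|\le C_{jk}\langle\zeta\rangle^{-1-k}$.*

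*Proof.* For $3/11\le\theta\le1/3$ set
$$W(\zeta)=\zeta+\frac\alpha{1+\zeta}-\frac\beta{(1+\zeta)^2},\qquad\alpha=\frac{8(11\theta-3)}{34\theta-31\theta^2-6},\qquad\beta=\theta\alpha,$$
and $Z^0=W-\zeta$. The denominator of $\alpha$ is positive, and $d\alpha/d\theta$ has the sign of $341\theta^2-186\theta+36>0$. So $(\alpha,\beta)$ increases from $(0,0)$ to $(48/17,16/17)$.

*Immersion.* We have
$$(1+\zeta)^3W'=\zeta^3+3\zeta^2+(3-\alpha)\zeta+1-\alpha+2\beta .$$
By the Routh–Hurwitz criterion, this has no zero in $\operatorname{Re}\zeta\ge0$ if $\alpha+\beta<4$ and $\alpha-2\beta<1$. The first inequality holds since $\alpha+\beta\le64/17$. The second is equivalent to $145\theta^2-102\theta+18>0$, and this quadratic has discriminant $-36$.

*Overlap.* With $\xi=1+\zeta$,
$$\operatorname{Im}W=\operatorname{Im}\xi\,\big(1-\alpha|\xi|^{-2}+2\beta|\xi|^{-4}\operatorname{Re}\xi\big).$$
For $\theta=1/3$ this vanishes at the interior points $\zeta=(1\pm i\sqrt{84})/17$, where $\operatorname{Re}\xi=18/17$ and $|\xi|^2=24/17$. Since $W$ has real coefficients, it takes the same value at both points.

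*The parameter $\mu$.* Let $W^*(\zeta)=W(-\zeta)$, which equals $\overline W$ on the boundary. The only pole of $W^*W'$ in $\operatorname{Re}\zeta\ge0$ is $\zeta=1$. The principal part there is $-m_1/(\zeta-1)-m_2/(\zeta-1)^2$, where
$$4m_2=\beta(4-\alpha+\beta),\qquad8m_1=2\alpha(4-\alpha+\beta)+\beta(2\alpha-3\beta).$$
The formula for $\alpha$ is chosen so that $3m_1=11m_2$. Since $\alpha-\beta<1+\beta<2$,
$$\frac d{d\theta}\frac{4m_2}\theta=2(2-\alpha+\beta)\frac{d\alpha}{d\theta}+\alpha^2>0 .$$
So $\mu=m_2(\theta)/m_2(1/3)\in[0,1]$ is a smooth parameter, and $m_1,m_2$ are both proportional to it.

*The velocity.* It follows that
$$\phi=\mu\partial_\mu W-\tfrac12W,\qquad\psi=-\frac{(\mu\partial_\mu-1)(W^*W')}{W'}$$
are holomorphic in $\operatorname{Re}\zeta\ge0$. By Goursat's representation,
$$\mathsf u=\phi-W\,\overline{\phi'/W'}-\overline\psi,\qquad\mathsf p=-4\operatorname{Re}(\phi'/W')$$
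is a planar Stokes flow in the variable $W$. Its traction is $-2i$ times the arclength derivative of $\phi+W\overline{\phi'/W'}+\overline\psi$. On the boundary, the conjugate of this expression is
$$\mu\partial_\mu W^*-\tfrac12W^*+W^*\phi'/W'+\psi=0 .$$
So the flow is stress-free, and $\mathsf u=2\phi$ on the boundary.

Put $w^0=\frac32(\mathsf u-\overline W)$ and $\pi^0=\frac32(\mathsf p-2)$. Then
$$(MX^0+w^0,\,4+\pi^0)=\tfrac32(\mathsf u,\mathsf p)+\big(\operatorname{diag}(\tfrac12,-1,\tfrac12)X^0,\,1\big).$$
The last pair has stress $\operatorname{diag}(0,-3,0)$, which exerts no traction on a cylinder parallel to $e_2$. This proves 2. On the boundary,
$$3Z^0_3e_3+w^0=\tfrac32(W+\overline W)+3\phi-\tfrac32\overline W=3\mu\partial_\mu W,$$
which is 3. Finally, $W-\zeta$, $\phi+W/2$ and $\psi+W$ are rational in $\zeta$ and smooth in $\mu$, and they vanish at $\zeta=\infty$ and at $\mu=0$. This gives 4. ∎

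### 6.3. Proof of Proposition 2.4

We localize the planar solution by varying its parameter slowly. For large $L$ and $\mu=e^{3s}$, set
$$(\bar Z,\bar w,\bar\pi)(\mu,y)=(Z^0,w^0,\pi^0)(\mu\chi_L(y),y),\qquad\bar X=\mathrm{id}+\bar Z .$$
In Steps 1–3 we work in $E^3$, and constants are independent of $L$ and $\mu$.

*Step 1: the residual.* A derivative falling on $\chi_L$ gives a factor $\mu/L$ and restricts the support to $B_{2L}$. Note that
$$L^{-1}\|\langle\zeta\rangle^{-1}\|_{L^2(B_{2L})}+L^{-1}\|\langle\zeta\rangle^{-2}\|_{L^{6/5}(B_{2L})}\le CL^{-1/6}.\tag{6.1}$$
For a fixed small $c$, the maps $X=\bar X+Y$ with $\|Y\|_{E^3}\le c\mu$ satisfy the hypotheses of Lemmas 3.1 and 3.2 uniformly, and $\|\nabla X-I\|_{\mathfrak A}\le C\mu$. For these maps, solutions of (2.2) obey
$$\|v\|_{E^3}+\|q\|_{H^2}\le C\big(\|f\|_{L^{6/5}\cap H^1}+\|(F,g)\|_{H^2}\big).\tag{6.2}$$

Let $\Sigma^0=\Sigma_{X^0}(w^0,\pi^0)+F_{X^0}$ and $\bar\Sigma=\Sigma^0(\mu\chi_L(y),y)$. Then $\bar\Sigma e_3=0$ on the boundary. So $(\bar w,\bar\pi)$ solves (2.2) for $\bar X$ with data $(f,F_{\bar X}+F,g)$, where
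$$f=-\operatorname{div}\bar\Sigma,\qquad F=\bar\Sigma-\Sigma_{\bar X}(\bar w,\bar\pi)-F_{\bar X},\qquad g=\operatorname{div}_{\bar X}\bar w .$$
By Lemma 6.2, $F$ and $g$ are $O(\mu L^{-1}\langle\zeta\rangle^{-1})$, while $f$ and $\Delta\partial_s\bar Z$ are $O(\mu L^{-1}\langle\zeta\rangle^{-2})$. The same bounds hold for their derivatives. By (6.1), (6.2) and the corresponding estimate for the Dirichlet Laplacian,
$$\|w_{\bar X}-\bar w\|_{E^3}+\|\pi_{\bar X}-\bar\pi\|_{H^2}+\|(1-\Pi)\partial_s\bar Z\|_{E^3}\le C\mu L^{-1/6}.$$
Property 3 gives $\partial_s\bar Z=3\bar Z_3e_3+\bar w$ on the boundary. Hence
$$\|\partial_s\bar Z-\mathcal G(\bar Z)\|_{E^3}\le C\mu L^{-1/6}.\tag{6.3}$$

*Step 2: the derivative of $\mathcal G$.* For $X=\bar X+Y$ as above, (6.2) also gives $\|w_X-\bar w\|_{E^3}+\|\pi_X-\bar\pi\|_{H^2}\le C\mu$. So $\|(\nabla w_X,\pi_X)\|_{\mathfrak A}\le C\mu$.

The derivative of $(w_X,\pi_X)$ in a direction $\dot Z\in E^3$ solves (2.2) with $f=0$. Its data $F,g$ are linear in $\nabla\dot Z$, with coefficients that are smooth functions of $(\nabla X,\nabla w_X,\pi_X)$. These coefficients, and those of the system, differ from their values at $X=\mathrm{id}$ by $O(\mu)$ in $\mathfrak A$. By (6.2),
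$$\|\mathcal G'(\bar Z+Y)-3Q\|_{E^3\to E^3}\le C\mu .\tag{6.4}$$

*Step 3: an exact orbit.* Let $h_0=\partial_\mu\bar Z|_{\mu=0}$ and $h=Qh_0$. Dividing (6.3) by $\mu$ and letting $\mu\to0$ gives $\|h_0-h\|_{E^3}\le CL^{-1/6}$. Hence $\hat Z=\bar Z-\mu(h_0-h)$ still satisfies (6.3) and, with $c/2$ in place of $c$, (6.4).

The first two $\mu$-derivatives of $\hat Z$ are $O(L^{1/2})$ in $E^3$. Also $\hat Z=\mu h+O(\mu^2L^{1/2})$ and $Qh=h$. Taylor's formula for $\mathcal G$ at $0$ therefore bounds the residual of $\hat Z$ by $C\mu^2L$ when $\mu\le L^{-2}$. Using (6.3) for larger $\mu$, we get
$$d(0)\le C\big(L^{-1}+L^{-1/6}\log L\big).$$

For large $L$, Lemma 6.1(a) yields a solution $Z^*$ of (2.3) on $(-\infty,0]$, with $e^{-3s}Z^*(s)\to h$ as $s\to-\infty$. Moreover $Z^*(0)\to Z^0(1,\cdot)$ locally uniformly as $L\to\infty$. Fix $L$ so large that $\mathrm{id}+Z^*(0)$ overlaps.

*Step 4: stability.* The closure of $\{\mathrm{id}+Z^*(s)\}$ is compact in $\mathcal I$, and $\|Z^*(s)\|_{\mathcal E}\le Ce^{3s}$. Since $\mathcal G$ is smooth, Lemma 6.1(b) applies in $\mathcal E$ with $\hat Z=Z^*$. For $\delta=e^{3s_0}$ we have $\|Z^*(s_0)-\delta h\|_{\mathcal E}=o(\delta)$. So for small $\delta$, a solution starting at time $s_0$ within $\eta\delta$ of $\delta h$ is within $C\eta$ of $Z^*(0)$ at time $0$. It overlaps if $\eta$ is small. ∎

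This completes the proof of Theorem 1.2.

## 7. Curved surfaces and surface tension

**Proof of Theorem 1.3.** Section 2 provides $u^\sharp\in\mathcal C(\mathbb H)$ of arbitrarily small norm whose solution $(X^\sharp,v^\sharp)$ overlaps at some time $T$. We may assume that $x_0=0$ and that the inner normal there is $e_3$.

Dilate the problem by a large factor $\lambda$. The domain becomes $\Omega_\lambda=\lambda\Omega$, the surface tension becomes $\sigma_\lambda=\sigma/\lambda$, and $u_*$ becomes $U=(u_*)_\lambda$, with $\|U\|_{E^3}\to0$. The domains $\Omega_\lambda$ are uniformly smooth and converge locally to $\mathbb H$. Their second fundamental forms are bounded in every $H^m(\partial\Omega_\lambda)$. By (1.3) there are $u^{\sharp,\lambda}\in\mathcal C(\Omega_\lambda)$ converging to $u^\sharp$ in $C_c^\infty$.

Suppose that, along a sequence $\lambda\to\infty$, there are regular solutions $(X,v,q)$ of (1.2) on $[0,T]$ with data $U+u^{\sharp,\lambda}$. We prove that a subsequence of $X(T)$ converges locally uniformly to $X^\sharp(T)$. It follows that for all large $\lambda$ every such solution overlaps at time $T$. Undoing the dilation then proves the theorem.

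Put
$$\Lambda(t)^2=\int_0^t\big(\|\nabla v\|_{H^2}^2+\|a\|_{H^1}^2\big),\qquad A(t)=1+\|\nabla X(t)-I\|_{H^2}.$$
For a constant $R$ to be chosen, let $T_\lambda\le T$ be the largest time with $\Lambda(T_\lambda)\le R$. All estimates below are on $[0,T_\lambda]$, for $\lambda$ large depending on $R$. Constants $C$ are independent of $R$ and $\lambda$.

*Step 1: convergence.* The field $v-U=u^{\sharp,\lambda}+\int_0^ta$ is bounded by $C(R)$ in $C^{1/2}H^1\cap L^\infty H^2\cap L^2H^3$. Also
$$A+\|\kappa\|_{H^{1/2}(\partial\Omega_\lambda)}\le C(R),\qquad\|\partial_t\kappa\|_{L^2(\partial\Omega_\lambda)}\le C(R)\|\nabla v\|_{H^2}.\tag{7.1}$$
The pressure is bounded in $L^2E^2$. This follows from Lemma 3.2, the momentum equation and the uniform inequality $\|q\|_6\le C(\|\nabla q\|_2+\|q\|_{L^2(\partial\Omega_\lambda)})$.

Pass to a subsequence along which $T_\lambda$ converges. After flattening the boundary, a further subsequence of the solutions converges locally to a regular solution in $\mathbb H$ with $\sigma=0$. By uniqueness the limit is $(X^\sharp,v^\sharp)$.

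Apply (5.2) to $\hat v=v-\nabla X\,U$. There is now also a boundary term, which is $o(1)$ by (7.1). Since $U\to0$ in $E^3$,
$$\|\hat v(t)\|_2^2+4\int_0^t\|D_Xv\|_2^2=\|u^\sharp\|_{L^2(\mathbb H)}^2+o(1)$$
uniformly in $t$. The limit satisfies the same identity without error. By weak lower semicontinuity of the dissipation, $\limsup\|\hat v(t_\lambda)\|_2\le\|v^\sharp(t)\|_2$ whenever $t_\lambda\to t$. So no $L^2$ mass of $v-U$ escapes to infinity, uniformly in time.

Local compactness, and interpolation of the tails with the bounds above, now give
$$\|v-U\|_{L^\infty(H^1\cap W^{1,4})}+\|v-U\|_{L^2(H^2\cap W^{2,4})}\le C.\tag{7.2}$$
This constant is determined by $v^\sharp$ and does not depend on $R$. Consequently $n\le C$ and $\|\nabla X-I\|_{H^1\cap W^{1,4}}\le C$. Moreover $\nabla X$ has a modulus of continuity in $(t,y)$ that is independent of $R$ and $\lambda$.

*Step 2: acceleration and pressure.* Surface tension adds $\sigma_\lambda\int_{\partial\Omega_\lambda}\kappa\,\psi\cdot\nu$ to the left side of (4.1), where $\nu$ is the normal of the reference domain. So (4.5) holds with the additional term $C\sigma_\lambda\|\partial_t\kappa\|_{L^2}\|b\|_{H^1}$ on the right.

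The uniform continuity of $\nabla X$ gives Korn's inequality in the form $\|b\|_{H^1}\le C(\|D_Xb\|_2+\|b\|_2)$. Also $\|a\|_2\le\|b\|_2+C$. Thus
$$\frac d{dt}\|b\|_2^2+c\|b\|_{H^1}^2\le C\big(1+\|b\|_2^2+\|\nabla v\|_{H^1}^2\big)+C(R)\sigma_\lambda^2\|\nabla v\|_{H^2}^2 .$$
We have $\|b(0)\|_2\le C$, by the argument in Lemma 4.1 with $\sigma_\lambda\kappa$ added to the trace of $q_0$. Gronwall's lemma and (7.2) yield
$$\|a\|_{L^\infty L^2}+\|a\|_{L^2H^1}\le C.\tag{7.3}$$

The momentum equation bounds $\|\nabla q\|_{L^2\cap L^4}$ by $C(\|\nabla v\|_{H^1\cap W^{1,4}}+\|a\|_{H^1})$. Lemma 3.2 with $m=1$ bounds the trace of $q$. Therefore
$$\int_0^{T_\lambda}N^2\,dt\le C,\qquad N:=\|(\nabla v,q)\|_\infty+\|(\nabla^2v,\nabla q)\|_{L^2\cap L^3}+\|\nabla v\|_2+\|q\|_{L^2(\partial\Omega_\lambda)}.\tag{7.4}$$

*Step 3: third derivatives.* Fix a small $\eta>0$. By Step 1 we can divide $[0,T_\lambda]$ into at most $C$ intervals, and cover $\overline{\Omega_\lambda}$ by balls of a fixed radius with bounded overlap, so that the following holds. On each interval and each boundary ball there are uniformly smooth, time-independent coordinates in which the domain is $\mathbb H$ and, after a rotation of the target, $|\nabla X-I|\le\eta$.

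Let $\vartheta$ belong to a subordinate partition of unity. Subtract from $v$ its mean on the ball, and put
$$k=\vartheta\kappa,\qquad\mathcal T=\|\nabla^3(\vartheta v)\|_2+\|\nabla^2(\vartheta q)\|_2 .$$
Write the boundary conditions as $2\nu_X\cdot D_Xv\,\nu_X-q=-\sigma_\lambda\kappa$ and $\partial_iX\cdot D_Xv\,\nu_X=0$, $i=1,2$. Then $(\vartheta v,\vartheta q)$ solves the flat Stokes system with normal stress $-\sigma_\lambda k$, up to errors in the force, the divergence and the stress. The norms of these errors in $\dot H^1$, $\dot H^2$ and $\dot H^{3/2}(\partial\mathbb H)$, respectively, are at most $C_1\eta\mathcal T+\ell_\vartheta$.

Here $C_1$ is an absolute constant. The quantity $\ell_\vartheta$ is a multiple of the local $L^2$ norms of $a$, $\nabla a$, the lower derivatives of $(v,q)$, and the products
$$\big(|\nabla^3X|+|\nabla^2X|^2\big)|(\nabla v,q)|,\qquad|\nabla^2X|\,|(\nabla^2v,\nabla q)|,$$
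together with the lower order terms produced by the cut-off. By Hölder's inequality and (7.2),
$$\sum_\vartheta\ell_\vartheta^2\le C\big(\|a\|_{H^1}^2+A^2N^2\big).$$

Differentiating $\kappa=-g^{ij}\nu_X\cdot\partial_i\partial_jX$ in time, where $g_{ij}$ is the induced metric, gives $\partial_tk=\Delta'(\vartheta v_3)$ up to an error with the same bound in $\dot H^{1/2}$.

For harmonic $\phi$, the flat Stokes flow $(\phi e_3-y_3\nabla\phi,\,-2\partial_3\phi)$ has zero tangential stress and normal stress $-2|\nabla'|\phi$. So the normal stress $-\sigma_\lambda k$ produces the vertical boundary velocity $\frac12\sigma_\lambda|\nabla'|^{-1}k$. For small $\eta$, the flat estimates give
$$\mathcal T\le C_2\big(\sigma_\lambda\|k\|_{\dot H^{3/2}}+\ell_\vartheta\big),\qquad\big\|\partial_tk+\tfrac12\sigma_\lambda|\nabla'|k\big\|_{\dot H^{1/2}}\le C_2\big(\eta\mathcal T+\ell_\vartheta\big),$$
with $C_2$ absolute.

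If $\sigma>0$, the boundary condition shows $k\in L^2H^{3/2}$, so we may pair the second relation with $\sigma_\lambda|\nabla'|^2k$. For small $\eta$ this gives
$$\sigma_\lambda\frac d{dt}\|\nabla'k\|_2^2+c\,\mathcal T^2\le C\ell_\vartheta^2 .$$
If $\sigma=0$, this inequality follows from the first relation alone. On interior balls we subtract the mean of $q$ as well, and obtain $\mathcal T\le C\ell_\vartheta$.

Sum over $\vartheta$ and pass through the boundedly many time intervals. Since $\sigma_\lambda\|\kappa\|_{L^2}^2=o(1)$ and $\|\kappa(0)\|_{H^1}\le C$, estimate (7.3) gives
$$\sigma_\lambda\|\kappa(t)\|_{H^1}^2+\int_0^t\|\nabla v\|_{H^2}^2\le C+C\int_0^tA^2N^2 .$$
Now $A(t)^2\le C+C\int_0^t\|\nabla v\|_{H^2}^2$. Gronwall's lemma, (7.3) and (7.4) imply $\Lambda(T_\lambda)\le C_*$, with $C_*$ independent of $R$.

Choose $R>C_*$. Then $T_\lambda=T$ for large $\lambda$, and Step 1 gives the required convergence. ∎

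## 8. Concluding remarks

Up to a dilation, the data of Theorem 1.2 have the form $\delta\varphi^0+\varepsilon\sum_{j=1}^N\varphi_{\lambda_j}$ with $N\varepsilon=\frac13\log(1/\delta)$. The first term makes the dent and the sum compresses it. The strain felt by the dent is the $\ell^1$ sum of the amplitudes, which is the quantity that maximal $L^1$-regularity controls.

The separation of the scales $\lambda_j$ comes from limiting arguments, so we obtain no quantitative bound on higher norms of the data. We have also treated only three dimensions. The solution of Section 6.2 is planar, but in the plane the energy is critical, and the summation in Section 5.1 would require an additional decay estimate.
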